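\documentclass{amsart}

\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem*{Lem}{Lemma}
\newtheorem*{Def}{Definition}
\newtheorem*{Prop}{Proposition}
\newtheorem*{Cor}{Corollary}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}

\numberwithin{equation}{subsection}

\newcommand{\GO}{{\rm GO}}
\newcommand{\PGO}{{\rm PGO}}
\newcommand{\SO}{{\rm SO}}
\newcommand{\Spin}{{\rm Spin}}
\newcommand{\End}{{\rm End}}
\newcommand{\cor}{{\rm cor}}
\newcommand{\sn}{{\rm sn}}
\newcommand{\Sn}{{\rm Sn}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\mut}{\boldsymbol{\mu}_2}
\newcommand{\Fb}{\overline{F}}
\newcommand{\Kb}{\overline{K}}

\begin{document}

\title{A norm principle for spin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the norm principle for the spin group and the extended Clifford group of any non-degenerate quadratic form of even dimension over any field. This is the case of quadratic forms in the problem for type $D_n$ left open by Barquero and Merkurjev. The proof rests on the factorization of a similitude into an involution and a similitude with scalar square. As an application, we answer Serre's question on zero-cycles of degree one for a new class of reductive groups.
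\end{abstract}

\maketitle

\section*{Introduction}
We show that over a separable quadratic extension, every proper similitude of a quadratic form is an isometry times a point of a torus defined over the base field. Our reason for wanting such a decomposition is that norms are easy to take on tori. It leads to the following property for a class of groups where it has been an open problem.

\begin{Def}
{\rm Let $G$ be a (connected) reductive group over a field $K$. We say that $G$ satisfies the {\it norm principle} if
\[
N_{L/K}\bigl(f(G(L))\bigr) \subset f(G(K))
\]
for every homomorphism $f$ from $G$ to a commutative algebraic $K$-group $C$ and every finite separable extension $L/K$. Here $N_{L/K}:C(L)\to C(K)$ sends a point to the product of its conjugates.}
\end{Def}

The prototypes are the theorems of Scharlau on multipliers of similitudes \cite{Sch} and of Knebusch on spinor norms \cite{Kn}. Gille \cite{Gi} and Merkurjev \cite{Me1} proved the inclusion for points of $G(L)$ that are $R$-equivalent to the identity. Barquero and Merkurjev proved the norm principle when the Dynkin diagram of $G$ has no component of type $D_n$ ($n\geq 4$), $E_6$ or $E_7$ \cite{BM}.

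Type $D_n$ has remained open even for groups that come from quadratic forms. The method of Gille and Merkurjev does not settle this case, since the adjoint groups can have non-trivial $R$-equivalence \cite{Me2}. Bhaskhar isolated a scalar obstruction, defined up to spinor norms \cite{Bh}. Bhaskhar, Chernousov and Merkurjev showed that the principle holds for all forms over a complete discretely valued field of residue characteristic not two, provided it holds for all forms over all finite extensions of the residue field \cite{BCM} (see also \cite{So}). To our knowledge, these are the closest earlier results. We prove the principle for all forms over all fields.

Let $V$ be a $K$-vector space of dimension $2n\geq 4$ with a quadratic form $q$ whose polar form
\[
\langle v,w\rangle = q(v+w)-q(v)-q(w)
\]
is non-degenerate. The characteristic of $K$ is arbitrary. A similitude $g$ of $V$ satisfies $q(gv)=\mu(g)q(v)$ for a non-zero scalar $\mu(g)$, its multiplier. We write $\GO^+$ for the identity component of the group of similitudes, whose elements are called {\it proper}, and $\SO$ for the kernel of $\mu:\GO^+\to\Gm$. We set $\PGO^+=\GO^+/\Gm$. All of these are algebraic groups over $K$.

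Here is our decomposition.

\begin{ThmA}
Let $L/K$ be a separable quadratic extension and let $g\in\GO^+(L)$. Then there is a maximal torus $T$ of $\GO^+$, defined over $K$, such that $g=st$ with $s\in\SO(L)$ and $t\in T(L)$.
\end{ThmA}

The proof uses the fact that a similitude $g$ can be written as $h_1h_2$, where $h_1$ is an isometry, $h_1^2=1$ and $h_2^2=\mu(g)$. In characteristic not two, this is due to Wonenburger for isometries \cite{Wo} and to Vinroot for similitudes \cite{Vi}. Roche and Vinroot recast and extended these results in order to construct dualizing involutions of $p$-adic groups \cite{RV}. We take from \cite{RV} \S4 the way to produce $h_1$: when $V$ is a cyclic module over the algebra generated by $g$, one transports the adjoint involution of this algebra to $V$.

What we add is the following observation. The factor $h_2$ and its Galois conjugate are involutions modulo scalars, so they generate a dihedral group modulo scalars. In general position, the rotations of this group lie in a unique maximal torus, which is defined over $K$. A second use of the cyclic construction then turns $h_2$ into a point of this torus.

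Let $\Spin$ be the simply connected cover of $\PGO^+$ and let $Z$ be its center. For any field $F\supset K$, we have a connecting homomorphism $\delta:\PGO^+(F)\to H^1(F,Z)$ in flat cohomology. We set
\[
\Delta(F)=\delta(\PGO^+(F))=\ker\bigl(H^1(F,Z)\to H^1(F,\Spin)\bigr).
\]
Since $\GO^+(F)$ maps onto $\PGO^+(F)$, we also regard $\delta$ as a map on $\GO^+(F)$. The group $\Delta(F)$ is built from a subgroup of spinor norms and a quotient consisting of multipliers. The theorems of Knebusch and Scharlau say that these two pieces are respected by corestriction. The difficulty is to treat the extension, and Theorem~A does this at once in degree two.

\begin{Cor}
If $L/K$ is separable and quadratic, then $\cor_{L/K}\,\Delta(L)\subset\Delta(K)$.
\end{Cor}

\begin{proof}
Let $g\in\GO^+(L)$ and write $g=st$ as in Theorem~A. Then $\delta(g)=\delta(s)\delta(t)$. By Knebusch's theorem, $\cor_{L/K}\,\delta(s)\in\Delta(K)$ (see \S\ref{spinor}). As $T$ is commutative and defined over $K$, we have $\cor_{L/K}\,\delta(t)=\delta(N_{L/K}\,t)$ (see \S\ref{cores}). This also lies in $\Delta(K)$.
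\end{proof}

We say that a reductive $K$-group is {\it of orthogonal type} if its adjoint group is a product of Weil restrictions $R_{K_j/K}\,\PGO^+(V_j)$. Here each $K_j/K$ is finite and separable and each $V_j$ is a quadratic space over $K_j$ as above. The extended Clifford group of $q$ (\cite{KMRT} \S13.B), which is the group studied in \cite{BCM}, is an example. We can now give the main result.

\begin{ThmB}
\begin{enumerate}[a.]
\item For every finite separable extension $L/K$, we have $\cor_{L/K}\,\Delta(L)\subset\Delta(K)$.
\item Every reductive $K$-group of orthogonal type satisfies the norm principle.
\end{enumerate}
\end{ThmB}

Serre asked whether a torsor under a connected linear algebraic group must have a rational point if it has points over finite extensions whose degrees have greatest common divisor one \cite{Se}. In characteristic not two, Bhaskhar showed that the answer is yes for reductive groups with components of types $A$, $B$ and $C$, and that the missing ingredient in type $D$ is the norm principle \cite{Bh}. Her method and Theorem~B give the following.

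\begin{ThmC}
Suppose ${\rm char}\,K\neq2$. Let $G$ be a reductive $K$-group such that each $K$-simple factor of its adjoint group is of type $A$, $B$ or $C$ or of orthogonal type. Let $L_1,\ldots,L_r$ be finite separable extensions of $K$ whose degrees have greatest common divisor one. Then a $G$-torsor that has a point over each $L_i$ has a point over $K$.
\end{ThmC}

We also obtain the norm principle for all isotropic groups of type $E_6$ in characteristic not two. We do not prove it for all groups of type $D_n$. For orthogonal involutions on non-split algebras we have only a partial result, and we say nothing about trialitarian groups.

{\it Organization.} Theorem~A is proved in \S\S1 and 2, and the two parts of Theorem~B in \S\S3 and 4. In \S5 we treat isotropic groups and prove Theorem~C. In \S6 we explain what the argument gives for algebras with involution.

\section{Proof of Theorem~A: Cartan Algebras and the Cyclic Involution}
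\noindent
{\it Notation.} Let $F\supset K$ be a field with algebraic closure $\Fb$, and put $V_F=V\otimes_KF$. We write $x^*$ for the adjoint of $x\in\End_F(V_F)$ with respect to the polar form. Thus $g^*g=\mu(g)$ for any similitude $g$. A basis $e_1,\ldots,e_n,f_1,\ldots,f_n$ of $V_{\Fb}$ is {\it hyperbolic} if
\[
q\Bigl(\sum_i x_ie_i+\sum_i y_if_i\Bigr)=\sum_i x_iy_i.
\]

\subsection{} \label{cartan}
We call an $F$-subalgebra $E$ of $\End_F(V_F)$ a {\it Cartan algebra} if $E\otimes_F\Fb$ is the algebra of all diagonal matrices with respect to some hyperbolic basis. Such a basis is said to be {\it adapted} to $E$. A Cartan algebra is \'etale of dimension $2n$ and is its own centralizer.

If $xe_i=a_ie_i$ and $xf_i=b_if_i$ for all $i$, then $x^*e_i=b_ie_i$ and $x^*f_i=a_if_i$. Hence $*$ restricts to an automorphism of $E$. The invertible elements $x$ such that $x^*x$ is scalar form an algebraic $F$-group $T_E$. Over $\Fb$ it is given by $a_1b_1=\cdots=a_nb_n$, so it is a maximal torus of $\GO^+$. Any similitude that lies in $E$ belongs to $T_E(F)$.

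We say that a similitude $h$ of $V_F$ {\it reverses} $E$ if $hxh^{-1}=x^*$ for all $x\in E$. The next lemma is the construction of \cite{RV} \S4. We check that it preserves $q$ itself, so that it applies also in characteristic two.

\begin{Lem}
Every Cartan algebra $E$ is reversed by an isometry $j$ of $V_F$ with $j^2=1$.
\end{Lem}

\begin{proof}
The algebra $E$ is a product of fields, it acts faithfully on $V_F$, and $\dim E=\dim V_F$. Hence $V_F$ is free of rank one over $E$. Choose a generator $v$ and set
\[
j(xv)=x^*v,\quad\quad x\in E.
\]
Then $j$ is $F$-linear, $j^2=1$ and $jx=x^*j$ for all $x\in E$. In an adapted basis, write $v=\sum_i (x_ie_i+y_if_i)$. For $x$ with diagonal entries $a_i,b_i$ as above,
\[
q(xv)=\sum_i a_ib_i\,x_iy_i=q(x^*v).
\]
Thus $j$ is an isometry.
\end{proof}

\subsection{} \label{generic}
We call a similitude $g$ {\it generic} if it has $2n$ distinct eigenvalues in $\Fb$ and none of them has square $\mu(g)$. This is a Zariski open condition on $g$.

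\begin{Lem}
If $g$ is a generic similitude of $V_F$, then $F[g]$ is a Cartan algebra.
\end{Lem}

\begin{proof}
Let $v_\lambda\in V_{\Fb}$ be an eigenvector for the eigenvalue $\lambda$. From $\lambda^2q(v_\lambda)=\mu(g)q(v_\lambda)$ we get $q(v_\lambda)=0$. Similarly $\langle v_\lambda,v_{\lambda'}\rangle=0$ unless $\lambda\lambda'=\mu(g)$. By non-degeneracy, $\lambda'=\mu(g)/\lambda$ is an eigenvalue and $\langle v_\lambda,v_{\lambda'}\rangle\neq0$. Since $\lambda'\neq\lambda$, the eigenvectors can be scaled and ordered to form a hyperbolic basis. The eigenvalues are distinct, so $\Fb[g]$ contains every diagonal matrix.
\end{proof}

\subsection{} \label{reversing}
We need two properties of reversing similitudes.

\begin{Lem}
Let $h$ and $h'$ be similitudes of $V_F$ that reverse Cartan algebras $E$ and $E'$ respectively.
\begin{enumerate}[a.]
\item We have $h^2=\mu(h)$ and $h^*=h$.
\item There is a $k\in\SO(\Fb)$ such that $khk^{-1}h'$ is generic.
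\end{enumerate}
\end{Lem}

\begin{proof}
Put $\beta=\mu(h)$ and $\beta'=\mu(h')$. Take a basis adapted to $E$. Conjugation by $h$ interchanges the projections onto $\Fb e_i$ and $\Fb f_i$, so $h$ interchanges these lines. As $\langle he_i,hf_i\rangle=\beta$, there are $c_i\in\Fb^\times$ with
\begin{equation}\label{shape}
he_i=c_if_i,\quad\quad hf_i=\beta c_i^{-1}e_i\quad\quad(i=1,\ldots,n).
\end{equation}
Therefore $h^2=\beta$ and $h^*=\beta h^{-1}=h$. This proves part~a.

Any two hyperbolic bases differ by an isometry. Interchanging $e_1$ and $f_1$ changes this isometry by a reflection and leaves the basis adapted to $E$. Thus, after conjugating $h$ and $E$ by an element of $\SO(\Fb)$, we may assume that one basis is adapted to both algebras. Then $h'$ also has the form (\ref{shape}), with constants $\beta'$ and $c_i'$. Hence
\[
hh'e_i=\lambda_ie_i,\quad\quad hh'f_i=\beta\beta'\lambda_i^{-1}f_i,\quad\quad\text{where }\lambda_i=\beta c_i'/c_i.
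\]
Now conjugate $h$ by the element of $\SO(\Fb)$ that sends $e_i$ to $d_ie_i$ and $f_i$ to $d_i^{-1}f_i$. This replaces $c_i$ by $d_i^{-2}c_i$, so the $\lambda_i$ can be given arbitrary non-zero values. We choose them so that the $2n$ scalars $\lambda_i$ and $\beta\beta'\lambda_i^{-1}$ are distinct. The product is then generic.
\end{proof}

\section{Proof of Theorem~A: The Second Factor and Its Conjugate} \label{conjugate}
Let $g\in\GO^+(L)$ and put $\beta=\mu(g)$. We fix an algebraic closure $\Kb$ of $K$ containing $L$. We write $\tau$ for the non-trivial automorphism of $L/K$, and also for the induced ring automorphism of $\End_L(V_L)=\End_K(V)\otimes_KL$. It commutes with $*$.

\subsection{}
It is enough to find a maximal $K$-torus $T$ of $\GO^+$ and an element $t\in T(L)$ with $\mu(t)=\beta$. Indeed, $s=gt^{-1}$ is then proper with multiplier one.

If $K$ is finite, any maximal $K$-torus $T$ will do. The kernel of $\mu:T\to\Gm$ is a torus, so $\mu:T(L)\to L^\times$ is onto by Lang's theorem. From now on we assume that $K$ is infinite. We will use twice that the rational points of a reductive group over an infinite field are Zariski dense (\cite{Bo} 18.3).

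\subsection{} \label{factor}
Over $\Kb$, the coset $g\,\SO$ consists of all proper similitudes with multiplier $\beta$. It therefore contains generic diagonal matrices. By density, $g\,\SO(L)$ contains a generic element. Since only $\beta$ matters, we may assume that $g$ is generic.

By Lemmas~\ref{generic} and \ref{cartan}, the algebra $L[g]$ is a Cartan algebra and is reversed by an isometry $j$ with $j^2=1$. We obtain the factorization
\[
g=j\cdot h,\quad\quad h=jg.
\]
The similitude $h$ has multiplier $\beta$. It reverses $L[g]$, because $g$ centralizes this algebra. The element $\tau(g)$ is also generic, and $\tau(h)$ reverses the Cartan algebra $L[\tau(g)]$.

\subsection{}
We next put $h$ and $\tau(h)$ in general position. The group $R=R_{L/K}(\SO_L)$ is reductive. Over $\Kb$ it becomes $\SO\times\SO$, and $k\in R(K)=\SO(L)$ corresponds to the pair $(k,\tau(k))$. Consider the set of pairs $(k_1,k_2)$ in $\SO(\Kb)\times\SO(\Kb)$ for which
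\[
k_1\,h\,k_1^{-1}\cdot k_2\,\tau(h)\,k_2^{-1}
\]
is generic. It is open, and it is non-empty by Lemma~\ref{reversing}. By density it contains a pair $(k,\tau(k))$ with $k\in\SO(L)$.

We replace $h$ by $khk^{-1}$. The new $h$ still has multiplier $\beta$ and still reverses a Cartan algebra. Thus $h^2=\beta$ and $h^*=h$, and now
\[
u=h\,\tau(h)
\]
is generic.

\subsection{}
Both $h$ and $\tau(h)$ are self-adjoint, so $u^*=\tau(h)\,h$. This gives
\begin{equation}\label{key}
\tau(u)=\tau(h)\,h=u^*\quad\quad\text{and}\quad\quad huh^{-1}=\beta\,\tau(h)\,h^{-1}=\tau(h)\,h=u^*.
\end{equation}
By Lemma~\ref{generic}, $L[u]$ is a Cartan algebra. In particular it contains $u^*$. The first identity in (\ref{key}) therefore shows that $L[u]$ is stable under $\tau$. By Galois descent,
\[
L[u]=E\otimes_KL,\quad\quad\text{where }E=L[u]\cap\End_K(V).
\]
Hence $E$ is a Cartan algebra over $K$, and $T=T_E$ is a maximal $K$-torus of $\GO^+$.

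The second identity in (\ref{key}) shows that $h$ reverses $L[u]$. By Lemma~\ref{cartan}, so does some isometry $j'$ of $V_L$. The product $t=hj'$ then centralizes $L[u]$ and so lies in $L[u]$. It is a similitude with multiplier $\beta$. Thus $t\in T(L)$ and $\mu(t)=\beta$, which proves Theorem~A.
\qed

\section{Proof of Theorem~B: Spin Groups}

\subsection{} \label{cores}
All cohomology is taken in the flat (fppf) topology. For smooth groups it agrees with Galois cohomology. Let $C$ be a commutative group scheme of finite type over $K$, and let $L/K$ be finite and separable. The norm $R_{L/K}(C_L)\to C$ induces $N_{L/K}$ on points. It also induces the corestriction
\[
\cor_{L/K}:H^1(L,C)=H^1(K,R_{L/K}(C_L))\longrightarrow H^1(K,C).
\]
These maps are functorial in $C$ and transitive in towers, and $\cor_{L/K}(z_L)=z^{[L:K]}$ for $z\in H^1(K,C)$. They commute with the connecting maps of exact sequences of commutative groups. If $M/K$ is a field extension and $L\otimes_KM=\prod_iL_i$ with each $L_i$ a field, then
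\begin{equation}\label{basechange}
(\cor_{L/K}\,z)_M=\prod_i\cor_{L_i/M}(z_{L_i}),\quad\quad z\in H^1(L,C).
\end{equation}

For example, let $T$ be a maximal $K$-torus of $\GO^+$. The inverse image $\widetilde T$ of $T/\Gm$ in $\Spin$ is a torus. On $T$, the map $\delta$ comes from the sequence $1\to Z\to\widetilde T\to T/\Gm\to1$. Hence $\cor_{L/K}\,\delta(t)=\delta(N_{L/K}\,t)$ for $t\in T(L)$, as asserted in the introduction.

If $K$ is finite, then $H^1(K,\Spin)$ is trivial by Lang's theorem. In that case $\Delta(K)=H^1(K,Z)$ and both the Corollary and Theorem~B(a) are obvious. We assume for the rest of this section that $K$ is infinite.

\subsection{} \label{spinor}
We recall some standard facts (see \cite{KMRT} \S\S12, 13, 23 and 29). The isogenies $\Spin\to\SO\to\PGO^+$ each have kernel $\mut$. They give an exact sequence
\[
1\longrightarrow\mut\overset{i}{\longrightarrow}Z\overset{\pi}{\longrightarrow}\mut\longrightarrow1.
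\]
We identify $H^1(F,\mut)$ with $F^\times/F^{\times2}$, so that corestriction becomes the field norm. The connecting map of the second isogeny is the multiplier, and that of the first is the spinor norm $\sn$. Thus
\begin{equation}\label{twoends}
\pi_*\delta(g)=\mu(g)F^{\times2}\quad(g\in\GO^+(F)),\quad\quad\quad\delta(s)=i_*\sn(s)\quad(s\in\SO(F)).
\end{equation}
The image $\Sn(F)$ of $\sn$ is the kernel of $H^1(F,\mut)\to H^1(F,\Spin)$. It consists of the classes of products of an even number of non-zero values of $q$ on $V_F$.

We use two classical theorems. Both hold in every characteristic (\cite{EKM} \S18).
\begin{enumerate}[(1)]
\item (Knebusch \cite{Kn}) For a finite extension $L/K$, we have $N_{L/K}\,\Sn(L)\subset\Sn(K)$.
\item (Springer) An anisotropic quadratic form stays anisotropic over an extension of odd degree. Consequently, by Witt cancellation, two non-degenerate forms of even dimension that become isometric over such an extension are isometric.
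\end{enumerate}
By (1) and (\ref{twoends}), for $s\in\SO(L)$,
\[
\cor_{L/K}\,\delta(s)=i_*N_{L/K}\,\sn(s)\in i_*\Sn(K)\subset\Delta(K).
\]
This is the other fact used in the proof of the Corollary.

\subsection{} \label{odd}
It remains to pass from quadratic extensions to arbitrary ones. The same reduction appears in \cite{BCM} in characteristic not two. We give the details.

\begin{Lem}
Let $M/K$ be a separable extension of odd degree and let $z\in H^1(K,Z)$. If $z_M\in\Delta(M)$, then $z\in\Delta(K)$.
\end{Lem}

\begin{proof}
Let $\beta\in K^\times$ represent $\pi_*z$. Squares are multipliers of scalars, so (\ref{twoends}) shows that $\beta$ is the multiplier of a similitude of $V_M$. By Springer's theorem, $q$ and $\beta q$ are isometric over $K$. That is, $\beta=\mu(g)$ for a similitude $g$ of $V$. Composing with a reflection if necessary, we may take $g\in\GO^+(K)$.

After replacing $z$ by $z\,\delta(g)^{-1}$, we may assume that $\pi_*z=1$. Then $z=i_*\lambda$ for some $\lambda\in K^\times/K^{\times2}$. By hypothesis, $\lambda$ has trivial image in $H^1(M,\Spin)$, so $\lambda_M\in\Sn(M)$. As $[M:K]$ is odd, Knebusch's theorem gives
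\[
\lambda=\lambda^{[M:K]}=N_{M/K}(\lambda_M)\in\Sn(K).
\]
Hence $z\in i_*\Sn(K)\subset\Delta(K)$.
\end{proof}

\subsection{}
Now let $L/K$ be finite and separable and let $z\in\Delta(L)$. Let $L'$ be a Galois closure of $L/K$, and let $M\subset L'$ be the fixed field of a Sylow $2$-subgroup of ${\rm Gal}(L'/K)$. Then $[M:K]$ is odd.

Write $L\otimes_KM=\prod_iL_i$. Each $L_i$ embeds in $L'$ over $M$. Since ${\rm Gal}(L'/M)$ is a $2$-group, $L_i/M$ is a tower of separable quadratic extensions. We have $z_{L_i}\in\Delta(L_i)$. Applying the Corollary at each step of the tower gives $\cor_{L_i/M}(z_{L_i})\in\Delta(M)$. By (\ref{basechange}), $(\cor_{L/K}\,z)_M\in\Delta(M)$. Lemma~\ref{odd} then gives $\cor_{L/K}\,z\in\Delta(K)$. This proves part~a of Theorem~B.
\qed

\section{Proof of Theorem~B: Reductive Groups}
The passage from part~a to part~b is formal, and is in substance contained in \cite{Me1, BM}.

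\subsection{} \label{property}
Let $H$ be any adjoint semisimple $K$-group. We write $\widetilde H$ for its simply connected cover, $Z$ for the center of $\widetilde H$ and $\delta:H(F)\to H^1(F,Z)$ for the connecting map. We say that $H$ has {\it property} (N) if
\[
\cor_{L/K}\,\delta(H(L))\subset\delta(H(K))
\]
for all finite separable extensions $L/K$.

This property clearly passes to products. It also passes to Weil restrictions. Indeed, let $H=R_{K'/K}H'$ with $K'/K$ finite and separable, and write $L\otimes_KK'=\prod_iL_i$. Then $H(L)=\prod_iH'(L_i)$. Under Shapiro's isomorphism, $\cor_{L/K}$ becomes the product of the maps $\cor_{L_i/K'}$.

By Theorem~B(a), the adjoint group of a group of orthogonal type therefore has property (N). Part~b is now a consequence of the following.

\subsection{} \label{formal}

\begin{Lem}
Let $G$ be a reductive $K$-group whose adjoint group $H$ has property {\rm (N)}. Then $G$ satisfies the norm principle.
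\end{Lem}

\begin{proof}
Let $f:G\to C$ be a homomorphism to a commutative group. We may replace $C$ by the image of $f$. Let $Z_G$ be the center of $G$, and let $\rho:\widetilde H\to G$ be the canonical map. Then $G$ is generated by $\rho(\widetilde H)$ and $Z_G$, and $f\circ\rho$ is trivial. Setting $G_1=\ker f$ and $Z_1=G_1\cap Z_G$, we obtain exact sequences
\begin{gather*}
1\to Z_1\to Z_G\to C\to1,\\
1\to G_1\to G\to C\to1,\\
1\to Z_1\to G_1\to H\to1.
\end{gather*}
Let $\partial:C(F)\to H^1(F,Z_1)$ be the connecting map of the first. By the second, an element $c\in C(F)$ lies in $f(G(F))$ if and only if $\partial c$ has trivial image in $H^1(F,G_1)$. The connecting map of the third is $\rho_*\delta$, where $\rho_*$ is induced by $\rho:Z\to Z_1$. Thus
\[
c\in f(G(F))\quad\Longleftrightarrow\quad\partial c\in\rho_*\delta(H(F)).
\]
Let $c\in f(G(L))$ and write $\partial c=\rho_*\delta(x)$ with $x\in H(L)$. By \S\ref{cores} and property (N),
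\[
\partial(N_{L/K}\,c)=\rho_*\bigl(\cor_{L/K}\,\delta(x)\bigr)\in\rho_*\delta(H(K)).
\]
Hence $N_{L/K}\,c\in f(G(K))$.
\end{proof}

\section{Some Applications}
Throughout this section, ${\rm char}\,K\neq2$.

\subsection{} \label{converse}
To combine Theorem~B with earlier results, we need a converse to Lemma~\ref{formal}.

\begin{Lem}
Let $1\to Z\to\widetilde M\to M\to1$ be a central isogeny of reductive $K$-groups, with connecting map $\delta$. Suppose that every reductive $K$-group with the same adjoint group as $M$ satisfies the norm principle. Then $\cor_{L/K}\,\delta(M(L))\subset\delta(M(K))$ for all finite separable extensions $L/K$.
\end{Lem}

\begin{proof}
Embed $Z$ in a quasi-trivial torus $P$. Let $G$ be the quotient of $\widetilde M\times P$ by $Z$, embedded by $z\mapsto(z,z^{-1})$. We have projections $p:G\to M$ and $f:G\to P/Z$. The kernel of $p$ is $P$, so $p$ is onto on $F$-points for every field $F\supset K$.

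Let $\partial:(P/Z)(F)\to H^1(F,Z)$ be the connecting map. For $x\in G(F)$, the fiber of $\widetilde M\times P$ over $x$ is a $Z$-torsor. Its two projections show that $\delta(p(x))=\partial(f(x))^{-1}$. Hence $\delta(M(F))=\partial f(G(F))$. The result follows from the norm principle for $f$, since $\partial\circ N_{L/K}=\cor_{L/K}\circ\partial$.
\end{proof}

\subsection{} \label{good}
Call an adjoint group {\it good} if each of its $K$-simple factors either is of orthogonal type or has no Dynkin component of type $D_n$ ($n\geq4$), $E_6$ or $E_7$. A reductive group with no such component satisfies the norm principle (\cite{BM} Theorem~1.1). By Lemma~\ref{converse} and \S\ref{property}, every good group therefore has property (N). For isotropic groups, it is enough to look at a Levi subgroup.

\begin{Prop}
Let $G$ be a reductive $K$-group with adjoint group $H$. Suppose that $H$ has a parabolic $K$-subgroup with a Levi subgroup $M$ whose adjoint group is good. Then $G$ satisfies the norm principle.
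\end{Prop}

\begin{proof}
By Lemma~\ref{formal}, it suffices to show that $H$ has property (N). By Lang's theorem we may assume that $K$ is infinite. Let $P=MU$ be the parabolic subgroup and let $MU^-$ be its opposite.

Take $x\in H(L)$. The dense open sets $xPU^-$ and $PU^-$ meet, so over $\Kb$ we have $x\in PU^-P=UU^-P$. Thus the set of $u\in U$ with $ux\in U^-MU$ is open and non-empty. As $U$ is an affine space, this set has an $L$-point. It follows that $H(L)$ is generated by $U(L)$, $U^-(L)$ and $M(L)$.

The groups $U$ and $U^-$ lift to $\widetilde H$, so $\delta$ is trivial on their points. Hence $\delta(H(L))=\delta(M(L))$. The inverse image of $M$ in $\widetilde H$ is a Levi subgroup and so is reductive. Lemmas~\ref{formal} and \ref{converse} now give $\cor_{L/K}\,\delta(M(L))\subset\delta(M(K))$.
\end{proof}

\begin{Cor}
A reductive $K$-group whose adjoint group is isotropic of type $E_6$ satisfies the norm principle.
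\end{Cor}

\begin{proof}
Let $M$ be a Levi subgroup of a minimal parabolic $K$-subgroup $P$ of the adjoint group. By Tits' tables \cite{Ti}, either $M$ has only components of type $A$ or it is of type $D_4$. In the second case, the last non-trivial term in the lower central series of the unipotent radical of $P$ affords an absolutely irreducible $8$-dimensional representation of $M$ over $K$. The derived group of $M$ preserves a non-degenerate quadratic form on this space. The form is unique up to scalars, so it can be taken to be defined over $K$. Thus $M$ is of orthogonal type. In both cases the Proposition applies.
\end{proof}

\subsection{}
{\it Proof of Theorem~C.}
We argue as in \cite{Bh}. Let $H$ be the adjoint group of $G$. Let $\xi\in H^1(K,G)$ be trivial over each $L_i$. Black has shown that Serre's question has a positive answer for adjoint groups of classical (non-trialitarian) type in characteristic not two \cite{Bl}. Hence $\xi$ has trivial image in $H^1(K,H)$, and so comes from a class $z\in H^1(K,Z_G)$.

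With notation as in \S\ref{formal}, the kernel of $H^1(F,Z_G)\to H^1(F,G)$ is $\rho_*\delta(H(F))$, where $\rho_*$ is now induced by $\rho:Z\to Z_G$. Thus $z_{L_i}\in\rho_*\delta(H(L_i))$ for each $i$. The group $H$ is good, so it has property (N) by \S\ref{good}. Therefore
\[
z^{[L_i:K]}=\cor_{L_i/K}(z_{L_i})\in\rho_*\delta(H(K)),\quad\quad i=1,\ldots,r.
\]
The right side is a subgroup of $H^1(K,Z_G)$, and the exponents have greatest common divisor one. Hence $z\in\rho_*\delta(H(K))$ and $\xi$ is trivial.
\qed

\section{Algebras with involution}
Suppose that ${\rm char}\,K\neq2$. Let $A$ be a central simple $K$-algebra of degree $2n\geq4$ with an orthogonal involution $\sigma$. The groups $\SO$ and $\GO^+$ are still defined (\cite{KMRT} \S23). Part of our argument survives in this setting.

\begin{Prop}
Theorem~A holds for $(A,\sigma)$ whenever the quadratic extension $L$ splits $A$.
\end{Prop}

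\begin{proof}
Write $A\otimes_KL=\End_L(W)$, so that $\sigma$ becomes the adjoint involution of a quadratic form on $W$. In \S\ref{conjugate}, the lemmas of \S1 were applied only over $L$ and $\Kb$. The field $K$ entered only through the $K$-groups $\SO$ and $\GO^+$ and the automorphism $\tau$ of $\End_L(V_L)$.

Here we take $\tau$ to be ${\rm id}_A\otimes\tau$. It commutes with $\sigma$, and it conjugates multipliers and characteristic polynomials. In particular it preserves generic similitudes. The argument of \S\ref{conjugate} therefore applies with $W$ in place of $V_L$ and $E=L[u]\cap A$.
\end{proof}

The norm principle for spinor norms is known for $(A,\sigma)$ \cite{Me1}. Hence the Corollary in the introduction also holds for quadratic extensions that split $A$. This does not yield Theorem~B for $(A,\sigma)$, since the intermediate fields in a tower need not split $A$.

When $A\otimes_KL$ is not split, there is no cyclic vector with which to build the isometry of Lemma~\ref{cartan}, and no such isometry need exist. This is the phenomenon that Lin, Sun and Tan observed for quaternionic classical groups \cite{LST}. The norm principle for a general $(A,\sigma)$ is not settled here.

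\end{document}
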